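\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\av}{\mathsf E_\omega}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\smallskip\noindent$\diamond$ \textit{#1}}

\title[The Boltzmann equation with soft potentials from particle systems]{Derivation of the Boltzmann equation from the Nanbu and Kac particle systems: all soft potentials and the optimal rate}
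\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove propagation of chaos for the Nanbu and Kac particle systems associated with the three-dimensional homogeneous Boltzmann equation without angular cut-off, for all soft potentials $\gamma\in(-3,0)$ and all angular singularities $\nu\in(0,2)$. No artificial diffusion is added. As long as the solution is bounded and has finite moments, the empirical measure converges at the optimal rate $N^{-1/2}$. Up to a factor $N^\e$, it fluctuates no more than an independent sample at every scale down to $N^{-1/3}$. When $\gamma+\nu>0$, we also obtain uniqueness and propagation of chaos for every initial probability measure of finite energy. The proofs use neither entropy nor Fisher information.
\end{abstract}

\maketitle

\section{Introduction}

The velocity distribution $f_t$ of a dilute, spatially homogeneous gas is governed by Boltzmann's equation
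\begin{equation}\label{eq:Bol}
\partial_tf_t(v)=\int_{\R^3\times\mathbb S^2}B(v-v_*,\sigma)\big(f_t(v')f_t(v_*')-f_t(v)f_t(v_*)\big)\,dv_*\,d\sigma ,
\end{equation}
in which $v'=\frac12(v+v_*+|v-v_*|\sigma)$ and $v'_*=v+v_*-v'$. Writing $\theta$ for the angle between $z=v-v_*$ and $\sigma$, we consider kernels of the form
\[
B(z,\sigma)=|z|^\gamma b(\cos\theta),\qquad \beta(\theta):=2\pi\sin\theta\,b(\cos\theta)\asymp\theta^{-1-\nu}\quad\text{as }\theta\to0,
\]
with $\gamma\in(-3,0)$ and $\nu\in(0,2)$. These are the \emph{soft potentials} without angular cut-off. They are singular both at small relative velocities and at small angles. A repulsive force $r^{-s}$ with $2<s<5$ gives $\gamma=\frac{s-5}{s-1}$ and $\nu=\frac2{s-1}$.

Equation \eqref{eq:Bol} rests on the assumption that colliding particles are independent. Kac \cite{Kac} proposed to justify this assumption from a Markov process with $N$ particles, by showing that the empirical measure converges to $f_t$ as $N\to\infty$. This is called \emph{propagation of chaos}; see \cite{Szn}. Nanbu \cite{Nan} introduced a variant in which a collision modifies only one of the two particles. Salem \cite{Sal} proved convergence, without a rate, for a Nanbu system that is mollified and perturbed by an auxiliary diffusion, when $\gamma\in(-2,-1)$ and $\gamma+\nu>0$. Here we remove the perturbation, treat Kac's system at the same time, cover all values of $\gamma$ and $\nu$, and obtain the optimal rate.

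Section 2 defines the particle systems, reviews earlier work, states Theorems \ref{thm:main} and \ref{thm:rough}, and outlines their proofs. Section 3 proves the estimate at all scales on which Theorem \ref{thm:main} rests. Section 4 deduces the two theorems. Appendix \ref{app:A} collects properties of the collision parametrization, and the other three appendices each prove one proposition.

\smallskip\noindent\textbf{Notation.}
\begin{itemize}
\item $B_R$ is the ball of radius $R$ centred at $0$, $\la v\ra=(1+|v|^2)^{1/2}$, and $\la g,\phi\ra=\int\phi\,dg$. The Wasserstein distances are $W_1$ and $W_2$. For a measure $g$ we set $J(g)=\sup_v\int|v-v_*|^\gamma g(dv_*)$.
\item $\chi$ is a smooth radial function with $\one_{B_1}\le\chi\le\one_{B_2}$ and $\sqrt{1-\chi}$ smooth. The function $\rho$ is a smooth radial probability density supported in $B_1$, and $\rho_\lambda=\lambda^{-3}\rho(\cdot/\lambda)$.
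\item $A\lesssim A'$ means $A\le CA'$ with $C$ independent of $N$, of the cut-offs and of the scales. A positive function $w$ is \emph{slowly varying at scale} $\lambda$ if $w(v)\lesssim w(v')$ whenever $|v-v'|\le\lambda$.
\item An event holds \emph{with overwhelming probability} if, for every $K$, its probability is at least $1-N^{-K}$ for large $N$.
\end{itemize}

\section{Preliminaries and main results}

\subsection{The Nanbu and Kac particle systems}
Our standing assumption is the following.
\begin{itemize}
\item[\textbf{(H)}] $\gamma\in(-3,0)$, $\nu\in(0,2)$, and for some $K_0>1$ we have $\beta(\theta)\le K_0\theta^{-1-\nu}$ on $(0,\pi)$ and $\beta(\theta)\ge K_0^{-1}\theta^{-1-\nu}$ on $(0,1/K_0)$.
\end{itemize}
For $z=v-v_*\ne0$ we write $v'=v+y$ and $v'_*=v_*-y$, where
\[
y=-\sin^2(\theta/2)\,z+\tfrac12\sin\theta\,|z|\,\omega
\]
and $\omega$ is a unit vector orthogonal to $z$. Let $\av$ be the average over $\omega$. Define the jump measure $\kappa_z$ by $\int F\,d\kappa_z=|z|^\gamma\int_0^\pi\beta(\theta)\,\av F(y)\,d\theta$, with $\kappa_0=0$. Then, for every $s>0$,
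\begin{equation}\label{eq:y}
|y|=|z|\sin(\theta/2),\quad y\cdot z=-|y|^2,\quad \av y=-\sin^2(\theta/2)\,z,\quad \int(|y|\wedge s)^2\,d\kappa_z\lesssim|z|^{\gamma+\nu}s^{2-\nu}.
\end{equation}
Set
\[
L_\theta\phi(v,z)=\av[\phi(v+y)-\phi(v)],\quad A_\theta\phi(v,v_*)=L_\theta\phi(v,z)+L_\theta\phi(v_*,-z),\quad \cA\phi=|z|^\gamma\int_0^\pi\beta\,A_\theta\phi\,d\theta .
\]
Taylor's formula gives $|A_\theta\phi|\lesssim\theta^2|z|^2\sup|\nabla^2\phi|$, the supremum being taken over the ball of diameter $[v,v_*]$.

A \emph{weak solution} on $[0,T]$ is a weakly continuous family of probability measures with bounded second moments, such that $\int_0^T\la f_t\otimes f_t,|z|^{\gamma+2}\ra dt<\infty$ and
\begin{equation}\label{eq:weak}
\la f_t,\phi\ra=\la f_0,\phi\ra+\frac12\int_0^t\la f_s\otimes f_s,\cA\phi\ra\,ds\qquad\text{for all }\phi\in C^2_c(\R^3).
\end{equation}
By dominated convergence, \eqref{eq:weak} extends to $C^2$ functions with bounded Hessian. In particular momentum and energy are conserved.

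We define the particle systems with a cut-off that may be arbitrarily small. Let $\vartheta_N(|z|,\theta)\in[0,1]$ be measurable, and let $\kappa^N_z$ and $\cA^N$ be obtained by replacing $\beta$ with $\vartheta_N\beta$. We require that the mass of $\kappa_z^N$ be bounded in $z$ and that
\begin{equation}\label{eq:cut}
\sup_{s\ge N^{-1/3}}\int_0^\pi\theta^2\big(1-\vartheta_N(s,\theta)\big)\beta(\theta)\,d\theta\le N^{-4}.
\end{equation}
For example, $\vartheta_N=\one_{|z|\ge\delta}\one_{\theta\ge\delta}$ is allowed for all small enough $\delta>0$. For $V=(V_1,\dots,V_N)\in(\R^3)^N$ put $z_{ik}=V_i-V_k$, and let $y\mathbf e_i$ be the vector with $y$ in position $i$ and $0$ elsewhere. The \emph{Nanbu system} ($\iota=0$) and the \emph{Kac system} ($\iota=1$) are the Markov processes $V(t)$ with generator
\[
\mathcal L^N\Phi(V)=\frac1{(1+\iota)N}\sum_{i\ne k}\int\big[\Phi(V+y\mathbf e_i-\iota y\mathbf e_k)-\Phi(V)\big]\,\kappa^N_{z_{ik}}(dy).
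\]
Their empirical measure is $\mu_t=\mu^N_t=\frac1N\sum_i\delta_{V_i(t)}$. For both systems, $\mathcal L^N\la\mu,\phi\ra=\frac12\la\mu\otimes\mu,\cA^N\phi\ra$.

None of our constants depends on $\vartheta_N$. The estimates therefore pass to every process obtained as a limit in law by removing the cut-off at fixed $N$, whether or not this limit is unique.

\subsection{Main results}
We first recall what is known. For Maxwell molecules and hard potentials, rates of convergence can be found in \cite{MM,Nor,CF} for Kac's system and in \cite{FM1} for Nanbu's.

For soft potentials and the Nanbu system, Xu \cite{Xu} obtained a rate when $\gamma\in(-1,0)$, $\nu\in(0,1)$ and $\gamma+\nu>0$. Salem's theorem \cite{Sal}, described above, adapts the work of Fournier and Hauray \cite{FH} on the Landau equation. It requires a bound on the entropy and on a moment of the initial law.

For Kac's system, progress followed the proof by Imbert, Silvestre and Villani \cite{ISV} that the Fisher information decreases. Using this property, Fournier and Mischler \cite{FM2} proved convergence for $\gamma\in(-2,0)$, and Tabary \cite{Tab} for $\gamma\in(-3,-2]$, both without a rate. Liu, Xu and Zhang \cite{LXZ} then bounded $\E W_2^2(\mu^N_t,f_t)$ by a power of $N$, at best $N^{-1/3}$, when $\gamma\in(-1,0)$, $\nu\in(0,1)$ and $\gamma+\nu>0$. They point out that their method stops at $\gamma=-1$. For the Landau--Coulomb equation, Feng and Wang \cite{FW} recently obtained a rate in relative entropy.

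\begin{theorem}\label{thm:main}
Assume \textbf{(H)}. Let $f$ be a weak solution on $[0,T]$ such that
\begin{equation}\label{eq:hyp}
\sup_{t\le T}\|f_t\|_{L^\infty}<\infty\qquad\text{and}\qquad\sup_{t\le T}\la f_t,|v|^k\ra<\infty\quad\text{for every }k .
\end{equation}
Start the Nanbu or the Kac system from independent velocities of law $f_0$.
\begin{itemize}
\item[$(i)$] There is a constant $C$ such that, for all $N\ge2$ and $\phi\in C^2_b(\R^3)$,
\[
\sup_{t\le T}\E\big|\la\mu^N_t-f_t,\phi\ra\big|^2\le\frac CN\,\|\phi\|_{C^2_b}^2 .
\]
\item[$(ii)$] Let $\e>0$. With overwhelming probability, the following bounds hold simultaneously for all $t\le T$, $x\in\R^3$, $\lambda\in[N^{-1/3},1]$ and $\psi\in C^2_c(B_1)$:
\[
\Big|\Big\la\mu^N_t-f_t,\ \lambda^{-3}\psi\Big(\frac{\cdot-x}\lambda\Big)\Big\ra\Big|\le\frac{N^\e\|\psi\|_{C^2_b}}{\sqrt{N\lambda^3}},\qquad
W_1(\mu^N_t,f_t)\le N^{-\frac13+\e},\qquad W_2^2(\mu^N_t,f_t)\le N^{-\frac12+\e}.
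\]
\end{itemize}
\end{theorem}

None of these exponents can be improved. The bound in $(i)$ and the first bound in $(ii)$ are the size of the fluctuations at $t=0$. Every measure with $N$ atoms is at $W_1$ distance at least $cN^{-1/3}$ from the bounded density $f_t$. Finally, $W_2^2$ has order $N^{-1/2}$ at $t=0$ when the support of $f_0$ has two separated parts \cite{FGui}.

Solutions satisfying \eqref{eq:hyp} are provided by \cite{HST} and \cite[Theorems 1.6 and 2.1]{ISV}. Suppose that $\beta\asymp\theta^{-1-\nu}$ on $(0,\pi/2]$ and that $\la v\ra^qf_0$ is bounded for every $q$. Then a bounded solution exists on some time interval. It is global under the criterion of \cite{ISV}, which always holds if $\gamma\ge-2$, and which is checked numerically there for the remaining inverse power laws. The moments of a bounded solution are propagated, by \eqref{eq:momA} below and Gronwall's lemma. Theorem \ref{thm:main} itself does not use that criterion.

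In a range that contains the one of \cite{Sal}, convergence holds with no regularity at all.

\begin{theorem}\label{thm:rough}
Assume \textbf{(H)} and $\gamma+\nu>0$. For every probability measure $f_0$ with finite second moment, and every $T$, there is exactly one weak solution $f$ starting from $f_0$. Consider the Nanbu or the Kac system, and suppose that $\mu^N_0\to f_0$ weakly in probability and $\sup_N\E\la\mu^N_0,|v|^2\ra<\infty$. Then $\sup_{t\le T}W_1(\mu^N_t,f_t)\to0$ in probability.
\end{theorem}

Compared with \cite{Sal}, this removes the perturbation, the mollification, the entropy bound and the higher moment. The uniqueness results of \cite{FGue,Xu} require some integrability of the data or of the solutions. To our knowledge, Theorem \ref{thm:main} gives the first rate for either system when $\gamma\le-1$, and the first convergence result for Nanbu's system when $\gamma+\nu\le0$.

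Some questions remain open. Our constants depend on $T$, and we do not remove the factor $N^\e$ in $(ii)$. Also, Theorem \ref{thm:main} needs bounded data with all moments, so it does not cover every initial datum allowed in \cite{Xu,FM2,Tab,LXZ}.

\subsection{Sketch of the proof}\label{sec:sketch}
Theorem \ref{thm:main} follows from a continuity argument that compares $\mu$ with $f$ at all scales at once. Arguments of this kind have been used for deterministic singular flows in \cite{HJ,NS}. Fix a small $\e>0$, let $\ell$ be the power of $2$ in $[N^{-1/3+\e},2N^{-1/3+\e})$, and set
\[
R=N^{\e^2},\qquad n=N^{4\e},\qquad X(\lambda)=(\ell/\lambda)^{3/2},\qquad \bar f_t=f_t\one_{B_R},\qquad h_t=\mu_t-\bar f_t .
\]
Thus $X(\lambda)$ has order $N^{3\e/2}(N\lambda^3)^{-1/2}$. We write $A\prec A'$ if $A\lesssim n^CA'$, and $A\ll A'$ if $A\lesssim N^{-c}A'$, where the exponents $C,c>0$ depend only on $\gamma$ and $\nu$. We take $\e$ small in terms of these exponents, so that $A\prec A'\ll A''$ implies $A\ll A''$. Then we take $N$ large.

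Let $\Delta_\lambda g=\varphi_\lambda*g$ be the Littlewood--Paley pieces, defined by $\hat\varphi_1=\chi$ and $\hat\varphi_\lambda(\xi)=\chi(\lambda\xi)-\chi(2\lambda\xi)$ for $\lambda=\frac12,\frac14,\dots$. Define the stopping time
\[
\tau=\inf\Big\{t\le T:\ \max_i|V_i(t)|>R,\ \text{ or }\ \|\Delta_\lambda h_t\|_{L^\infty}>X(\lambda)\text{ for some dyadic }\lambda\in[\ell,1]\Big\}.
\]

\begin{theorem}\label{thm:tau}
Under the assumptions of Theorem \ref{thm:main}, if $\e$ is small enough, then $\tau=\infty$ with overwhelming probability.
\end{theorem}

Call a configuration \emph{regular} if it lies in $B_R$ and no ball of radius $\ell$ contains more than $C_0N\ell^3$ particles. We shall see that $V(s)$ is regular for $s<\tau$, with $C_0$ depending only on $\sup_t\|f_t\|_{L^\infty}$. Regularity controls the pairs at distance more than $\ell$. Their contribution is described by
\[
\cA_>=(1-\chi(z/\ell))\,\cA,\qquad \cA^N_>=(1-\chi(z/\ell))\,\cA^N .
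\]

The main difficulty comes from closer pairs. Their drift $|z|^{\gamma+2}$ is unbounded when $\gamma<-2$, and in Nanbu's system each mutual collision brings them closer still. We do not try to keep them apart. Instead we correct the observable, by merging tight clusters of particles into their barycentres, so that collisions inside a cluster cannot increase it. This gives the following statement, proved in Appendix \ref{app:C}.

\begin{proposition}\label{prop:close}
There is an exponent $a\in(5/3,2)$ with $a>2-\nu$, depending only on $\nu$, with the following property. Let $\lambda\in[\ell,1]$. Let $w$ and $\phi_s$, $s_0\le s\le s_1$, be deterministic $C^2$ functions on $B_{4R}$, with $\phi_s$ Lipschitz in $s$, such that
\[
0<w\le1,\qquad\lambda^j|\nabla^jw|\lesssim w,\qquad\lambda^j|\nabla^j\phi_s|\le w\qquad(j\le2).
\]
Assume that for each $r\in(0,\ell)$ one can write
\begin{equation}\label{eq:dt}
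\partial_s\phi_s=\psi_1+\psi_2\qquad\text{with}\qquad|\psi_1|+r^2|\nabla^2\psi_2|\le n\,r^{2-\nu}\lambda^{-2}w .
\end{equation}
Then there is a function $F_s(V)$ such that
\begin{equation}\label{eq:F}
\Big|F_s(V)-\sum_i\phi_s(V_i)\Big|\prec\ell^{a+\nu}\lambda^{-2}\sum_iw(V_i)
\end{equation}
whenever $V$ is regular or one jump away from a regular configuration, and such that, on $\{\tau>s_0\}$, the process $\exp\big(F_s(V(s))-F_{s_0}(V(s_0))-\int_{s_0}^s\cD\big)$ stopped at $\tau$ is a supermartingale. Here
\begin{gather*}
\cD=N\la\mu,\partial_s\phi\ra+\frac N2\la\mu\otimes\mu,\cA_>^N\phi\ra+C\Gamma+n^C\ell^a\lambda^{-2}\cW,\\
\Gamma=\frac1N\sum_{|z_{ik}|\ge\ell}\int|\phi(V_i+y)-\phi(V_i)|^2\,d\kappa_{z_{ik}},\qquad
\cW=\sum_iw(V_i)+\frac{\ell^\nu}N\sum_{i\ne k}\int_{|y|>\ell}w(V_i+y)\,d\kappa_{z_{ik}} .
\end{gather*}
\end{proposition}

At small scales, grazing collisions erase the fluctuations faster than the other terms create them. The ellipticity behind this is that of \cite{ADVW}. At large scales we use the linearized equation, in the spirit of \cite{MM,Nor}. For $\ell,\theta_0\in(0,1)$ let
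\[
\tilde\cA\phi=(1-\chi(z/\ell))\,|z|^\gamma\int_0^\pi\big(\beta\wedge\theta_0^{-1-\nu}\big)A_\theta\phi\,d\theta .
\]

\begin{proposition}\label{prop:lin}
Let $(g_s)_{s\le t}$ be a measurable family of positive measures of mass at most $1$, with bounded second moments, and let $\phi\in C^2_b$. The equation
\[
\partial_s\phi_s(v)+\int\tilde\cA\phi_s(v,v_*)\,g_s(dv_*)=0,\qquad\phi_t=\phi,
\]
has a solution with bounded Hessian, and $\|\nabla^2\phi_s\|_{L^\infty}\le\|\nabla^2\phi\|_{L^\infty}\exp\big(C\int_s^tJ(g_u)\,du\big)$. The constant $C$ depends only on $\gamma,\nu,K_0$.
\end{proposition}

This is proved in Appendix \ref{app:D}. It is a second-order, dual counterpart of the $W_2$ estimate of Fournier and Gu\'erin \cite{FGue}, which involves the same quantity $J$. For Maxwell molecules, compare \cite{TV}. Theorem \ref{thm:rough} follows from it together with the next result. We prove that result in Appendix \ref{app:B} by a maximum principle, inspired by the one of Silvestre \cite{Sil} for classical solutions.

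\begin{proposition}\label{prop:reg}
Let $\gamma+\nu>0$. If $g$ is a weak solution and $g_0$ is not a Dirac mass, then $\int_0^TJ(g_t)\,dt<\infty$.
\end{proposition}

\section{Proof of Theorem \ref{thm:tau}}

We use the following three reductions without further comment.
\begin{itemize}
\item By \eqref{eq:hyp}, $\la f_t-\bar f_t,\la v\ra^4\ra\le N^{-20}$. Replacing $f$ by $\bar f$ thus causes errors much smaller than those we keep.
\item By \eqref{eq:cut}, $|(\cA_>-\cA^N_>)\phi|\lesssim N^{-4}|z|^{\gamma+2}\|\nabla^2\phi\|_{L^\infty}$. The difference between these operators is negligible in Sections \ref{sec:large} and \ref{sec:small}.
\item Up to and including time $\tau$, all particles lie in $B_{2R}$. If $|x|>4R$, then $\varphi_\lambda(\cdot-x)$ and its first two derivatives are $O(N^{-20})$ on $B_{3R}$. Hence only centres $x\in B_{4R}$ matter.
\end{itemize}

\subsection{Estimates before the stopping time}
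For $\Psi\ge0$, let $\Psi^*(v)=\sup_{|v'-v|\le\ell}\Psi(v')$.

\begin{lemma}\label{lem:dual}
Let $s<\tau$.
\begin{itemize}
\item[$(i)$] $V(s)$ is regular, and $\la\mu_s+\bar f_s,\Psi\ra\lesssim\int_{B_{2R}}\Psi^*$.
\item[$(ii)$] If $\zeta\in[\ell,1]$ and $\zeta^j|\nabla^j\psi|\le\Psi$ for $j\le2$, then $|\la h_s,\psi\ra|\lesssim X(\zeta)\int_{B_{3R}}\Psi^*$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $S=\sum_{\lambda\ge\ell}\Delta_\lambda$, whose symbol is $\chi(\ell\xi)$. Then $\|S\mu_s\|_{L^\infty}\lesssim1+\sum_\lambda X(\lambda)\lesssim1$. Choose a Schwartz function $g\ge\one_{B_1}$ with $\hat g$ supported in $B_1$. Since $\mu_s*g(\cdot/\ell)=(S\mu_s)*g(\cdot/\ell)$, every ball of radius $\ell$ has $\mu_s$-mass $O(\ell^3)$. This proves $(i)$.

For $(ii)$ we may multiply $\psi$ by $\chi(\cdot/R)$. Let $\tilde\varphi_\lambda$ be a kernel of the same type as $\varphi_\lambda$, with $\tilde\varphi_\lambda*\varphi_\lambda=\varphi_\lambda$. Then
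\[
\la h_s,\psi\ra=\sum_{\lambda\ge\ell}\la\Delta_\lambda h_s,\tilde\varphi_\lambda*\psi\ra+\la h_s,\psi-S\psi\ra .
\]
Bound $\|\tilde\varphi_\lambda*\psi\|_{L^1}$ by $C\|\psi\|_{L^1}$ if $\lambda\ge\zeta$, and by $C\lambda^2\|\nabla^2\psi\|_{L^1}$ if $\lambda<\zeta$. Both series are geometric and give the stated bound. The kernel of $S$ is even and has integral $1$. By Taylor's formula, $\psi-S\psi$ is therefore a superposition of translates of second derivatives of $\psi$, with total weight $O(\ell^2)$. We conclude by $(i)$, since $\ell^2\le\zeta^2X(\zeta)$.
\end{proof}

For a regular configuration we also have
\begin{equation}\label{eq:J}
\sup_v\int(|v-v_*|+\ell)^\gamma\,(\mu+\bar f)(dv_*)\lesssim1,\qquad\text{hence}\qquad\frac1N\sum_k\kappa_{z_{ik}}(|y|>\ell)\lesssim R^2\ell^{-\nu}.
\end{equation}

Let $\Omega_0$ be the event that $\max_i|V_i(0)|\le R$ and $\|\Delta_\lambda h_0\|_{L^\infty}\le X(\lambda)/4$ for all dyadic $\lambda\in[\ell,1]$. On $\Omega_0$ we have $\tau>0$. For fixed $x$, the variables $\varphi_\lambda(V_i(0)-x)$ have size and variance $O(\lambda^{-3})$. By Bernstein's inequality, a deviation $X(\lambda)/8$ of their mean has probability at most $2e^{-cN\ell^3}$. A union bound over a grid of mesh $N^{-5}$ in $B_{4R}$, together with \eqref{eq:hyp}, shows that $\Omega_0$ holds with overwhelming probability.

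\subsection{Moment estimates}
\begin{lemma}\label{lem:mom}
With overwhelming probability, $\max_i|V_i(\tau\wedge T)|\le R$.
\end{lemma}

\begin{proof}
Fix $k\ge2$. Since $\gamma+2\in(-1,2)$,
\begin{equation}\label{eq:momA}
|\cA\la\cdot\ra^k|+|\cA^N\la\cdot\ra^k|\lesssim|z|^{\gamma+2}(\la v\ra+\la v_*\ra)^{k-2}\lesssim(1+|z|^\gamma)(\la v\ra^k+\la v_*\ra^k).
\end{equation}
Apply Proposition \ref{prop:close} with $\lambda=1$, $\phi_s=\eta e^{-\Lambda s}\la v\ra^k$ and $w=C_k\eta\la v\ra^k$, where $\eta=N^{-2}R^{-2k}$ and $\Lambda$ is a large constant. Put $\Phi=\sum_i\phi_s(V_i)$. By \eqref{eq:J} and \eqref{eq:momA}, the first two terms of $\cD$ add up to at most $(C-\Lambda)\Phi$, with $C$ independent of $\Lambda$. Moreover $\Gamma\lesssim\eta^2NR^{2k+2}\ll\Phi$. Finally $\cW\prec\Phi$, because $w(v+y)\lesssim w(v)+w(v_*)$.

So $\cD\le0$ for a suitable $\Lambda$, and $|F-\Phi|\ll\Phi$ by \eqref{eq:F}. Jensen's inequality gives $\E[\one_{\Omega_0}\sum_i\la V_i(\tau\wedge T)\ra^k]\lesssim N$. On $\Omega_0$, the conclusion thus fails with probability $O(NR^{-k})$, and $k$ is arbitrary.
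\end{proof}

\subsection{Large scales}\label{sec:large}
We first show that the nonlinear term is smaller than the noise.

\begin{lemma}\label{lem:quad}
If $s<\tau$ and $\|\nabla^2\phi\|_{L^\infty}\le1$, then $|\la h_s\otimes h_s,\cA_>\phi\ra|\ll N^{-1/2}$.
\end{lemma}

\begin{proof}
Split the angular integral at $\theta_1=\ell^{1/8}$. Throughout, $v,v_*\in B_{4R}$.

\step{Small angles.} Let $q(v,v_*)=\int\nabla\phi\big(\frac{v+v_*}2+|z|x\big)\rho(x)\,dx$. This function is symmetric. It satisfies $|q-\nabla\phi(v)|\lesssim|z|$, and $|\nabla^jq|\lesssim|z|^{1-j}$ for $j=1,2$. The contribution of small angles to $\cA_>\phi$ is $G(v,v_*)+G(v_*,v)$, where
\[
G(v,v_*)=(1-\chi(z/\ell))\,|z|^\gamma\int_0^{\theta_1}\beta\,\av\big[\phi(v+y)-\phi(v)-y\cdot q\big]\,d\theta .
\]
By Lemma \ref{lem:A}$(i)$ and \eqref{eq:y}, $|\nabla^j_{v_*}G|\lesssim R^2\theta_1^{2-\nu}(|z|+\ell)^\gamma$ for $j\le2$. Lemma \ref{lem:dual}$(ii)$ with $\zeta=1$ gives $|\la h_s,G(v,\cdot)\ra|\lesssim R^5\theta_1^{2-\nu}X(1)$.

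\step{Large angles.} Call $G'$ their contribution. By Lemma \ref{lem:A}$(i)$,
\[
|\nabla_v^jG'|+|\nabla^j_{v_*}G'|\lesssim R^2\theta_1^{-\nu}(|z|+\ell)^\gamma\qquad(j\le2).
\]
Let $\psi(v)=\la h_s,G'(v,\cdot)\ra$. Then $|\psi|\lesssim R^5\theta_1^{-\nu}X(1)$ by Lemma \ref{lem:dual}$(ii)$, and $|\nabla^2\psi|\lesssim R^2\theta_1^{-\nu}$ by \eqref{eq:J}. Apply Lemma \ref{lem:dual}$(ii)$ again with $\zeta=\ell^{3/4}$, so that $\zeta^2=X(1)$ and $X(\zeta)=\ell^{3/8}$. The gradient of $\psi$ is controlled by interpolation, and we get $|\la h_s,\psi\ra|\lesssim R^8\theta_1^{-\nu}\ell^{3/8}X(1)$.

Both bounds are $\ll X(1)$, and $X(1)\prec N^{-1/2}$.
\end{proof}

\begin{lemma}\label{lem:large}
Let $\|\phi\|_{C^2_b}\le1$ and $t\le T$. Let $\phi_s$ be given by Proposition \ref{prop:lin} with $g=\bar f$ and $\theta_0^{2-\nu}=N^{-4}$. Then $|\nabla^j\phi_s|\lesssim\la v\ra^{2-j}$ for $j\le2$, $|\partial_s\phi_s|\lesssim\la v\ra^2$, and for all $u>0$
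\[
\mathbb P\Big(\Omega_0,\ \sup_{s\le t\wedge\tau}\sqrt N\,\big|\la h_s,\phi_s\ra-\la h_0,\phi_0\ra\big|>C+u\Big)\le2e^{-u}.
\]
\end{lemma}

\begin{proof}
Since $J(\bar f_s)\lesssim1$, the Hessian of $\phi_s$ is bounded. The equation then bounds $\partial_s\phi_s$ and $\phi_s$, and interpolation bounds the gradient.

Apply Proposition \ref{prop:close} to $\pm N^{-1/2}\phi_s$, with $\lambda=1$ and the constant function $w=R^3N^{-1/2}$. To check \eqref{eq:dt}, let $\psi_1$ and $\psi_2$ be the contributions of the angles $\theta\le r$ and $\theta>r$, and use Lemma \ref{lem:A}$(i)$. By \eqref{eq:J} and Lemma \ref{lem:dual}$(ii)$,
\[
\Gamma\lesssim\iint_{|z|\ge\ell}|z|^{\gamma+2}(\la v\ra+\la v_*\ra)^2\,d\mu\,d\mu\lesssim\la\mu,\la v\ra^4\ra\lesssim1+R^7X(1)\lesssim1 .
\]
The last term of $\cD$ and the error in \eqref{eq:F} are $\prec\ell^a\sqrt N\ll1$, because $a>3/2$.

Now subtract \eqref{eq:weak}, in which replacing $\cA$ by $\cA_>$ costs $O(\ell^{\gamma+5})\ll N^{-1/2}$. By the equation for $\phi_s$, the remaining drift is $\pm\sqrt N$ times
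\[
\la h,\partial_s\phi_s\ra+\tfrac12\la\mu\otimes\mu-\bar f\otimes\bar f,\cA_>\phi_s\ra=\tfrac12\la h\otimes h,\cA_>\phi_s\ra+O(N^{-3}).
\]
This is $\ll N^{-1/2}$ by Lemma \ref{lem:quad}. The maximal inequality for nonnegative supermartingales concludes the proof.
\end{proof}

Set $\lambda_0=R^{-80/\nu}$. For $\lambda\ge\lambda_0$ we have $\|\varphi_\lambda\|_{C^2_b}\lesssim\lambda_0^{-5}$. Apply Lemma \ref{lem:large} with $u=R$ to the normalized functions $\varphi_\lambda(\cdot-x)$, for $(t,x)$ in a grid of mesh $N^{-2}$ containing $t=T$. By Hoeffding's inequality, $|\la h_0,\phi_0\ra|\le R^3N^{-1/2}$ with overwhelming probability. The bound on $\partial_s\phi_s$ takes care of the times between grid points. Therefore, with overwhelming probability,
\begin{equation}\label{eq:low}
\|\Delta_\lambda h_s\|_{L^\infty}\le C\lambda_0^{-5}R^3N^{-1/2}\le X(\lambda)/2\qquad\text{for all }s\le\tau\wedge T\text{ and dyadic }\lambda\in[\lambda_0,1].
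\end{equation}

\subsection{Small scales}\label{sec:small}
Let $\lambda\in[\ell,\lambda_0]$ be dyadic, and put $t_\lambda=R^6\lambda^\nu$. For $w$ slowly varying at scale $\lambda$, define
\[
\Psi_\theta(v,z)=(|z|+\ell)^\gamma\Big(1\wedge\frac{\theta(|z|+\lambda)}\lambda\Big)^2\big(w(v)+\av w(v+y)\big).
\]
By Lemma \ref{lem:A}$(ii)$, $\Psi_\theta$ changes by a bounded factor when $v$ and $z$ move by $O(\ell)$. So the stars in Lemma \ref{lem:dual} can be dropped. Integrating in $v$ at fixed $z$ gives
\begin{equation}\label{eq:Psi}
\int_0^\pi\beta(\theta)\int\Psi_\theta(v,z)\,dv\,d\theta\lesssim|z|^\gamma(1+|z|/\lambda)^\nu\|w\|_{L^1}.
\end{equation}
The integral of the right side over $|z|\lesssim R$ is $O(R^5\lambda^{-\nu}\|w\|_{L^1})$.

We measure the defect in the equation for $h$ by the linear functional
\[
\cN_t(\psi)=\la h_t-h_0,\psi\ra-\frac12\int_0^t\la\mu_s\otimes\mu_s-\bar f_s\otimes\bar f_s,\cA_>\psi\ra\,ds .
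\]

\begin{lemma}\label{lem:noise}
With overwhelming probability, $|(\cN_t-\cN_s)(\varphi_\lambda(\cdot-x))|\le N^{-\e}X(\lambda)$ for all dyadic $\lambda\in[\ell,\lambda_0]$, all $x$, and all $s\le t\le\tau\wedge T$ with $t-s\le t_\lambda$.
\end{lemma}

\begin{proof}
Let $\eta=\lambda^3(N\lambda^3)^{-1/2}$. Apply Proposition \ref{prop:close} on an interval $[jt_\lambda,(j+2)t_\lambda]$, with
\[
\phi=\pm\eta\,\varphi_\lambda(\cdot-x),\qquad w=C\eta\lambda^{-3}\la(\cdot-x)/\lambda\ra^{-5}\le1 .
\]
We have $|\phi(v+y)-\phi(v)|^2\lesssim\eta\lambda^{-3}(1\wedge|y|/\lambda)^2(w(v)+w(v+y))$. Lemma \ref{lem:dual}$(i)$ and \eqref{eq:Psi} then give $\Gamma\lesssim N\eta^2\lambda^{-3}R^5\lambda^{-\nu}=R^5\lambda^{-\nu}$. The same argument, with $\ell$ in place of $\lambda$ in the definition of $\Psi_\theta$, gives $\cW\lesssim R^5N\eta$. In \eqref{eq:weak}, replacing $\cA$ by $\cA_>$ costs $O(\ell^{\gamma+5}\lambda^{-2})$ per unit time, and $\gamma+5>a$.

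Use the maximal inequality and divide by $N\eta=(N\lambda^3)^{1/2}$. Outside an event of probability $2e^{-R}$, the oscillation of $\cN(\varphi_\lambda(\cdot-x))$ on the interval, up to time $\tau$, is at most
\[
CR^{11}(N\lambda^3)^{-1/2}+n^C\ell^a\lambda^{\nu-2}.
\]
The first term is $O(R^{11}N^{-3\e/2}X(\lambda))$. The second is $\ll X(\lambda)$: both are powers of $\lambda$, and the claim holds at $\lambda=1$ since $a>3/2$, and at $\lambda=\ell$ since $a>2-\nu$. We conclude by a union bound over $\lambda$, $j$, and a grid of mesh $N^{-5}$ in $x$.
\end{proof}

\begin{lemma}\label{lem:small}
On the intersection of $\Omega_0$ with the event of Lemma \ref{lem:noise}, we have $\|\Delta_\lambda h_t\|_{L^\infty}\le X(\lambda)/2$ for all dyadic $\lambda\in[\ell,\lambda_0]$ and all $t\le\tau\wedge T$.
\end{lemma}

\begin{proof}
The argument is deterministic. Fix $x\in B_{4R}$, and let $t_0=(t-t_\lambda)_+$ and $\zeta=\lambda^{1/4}$.

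\step{Step one: freezing the coefficients.} Define
\[
L^\sharp\phi(v,z)=(1-\chi(z/\zeta))\,|z|^\gamma\int_0^{\zeta^3}\beta\,L_\theta\phi(v,z)\,d\theta,\qquad
\cK_s\phi(v)=\int L^\sharp\phi(v,x-v_*)\,\bar f_s(dv_*).
\]
The operator $\cK_s$ commutes with translations and generates a process with independent increments. Let $Z_s$ be its increment over $[s,t]$, and set $\phi_s=\E\,\varphi_\lambda(\cdot-x+Z_s)$. Then $\partial_s\phi_s=-\cK_s\phi_s$ and $\la h_t,\phi_t\ra=\Delta_\lambda h_t(x)$.

For $s\ge t_0$, the mean and the variance of $Z_s$ are $O(t_\lambda R^2\zeta^{3(2-\nu)})=O(R^8\zeta^6)$. Hence $w=\E\,\lambda^{-3}\la(\cdot-x+Z_s)/\lambda\ra^{-5}$ is slowly varying at scale $\lambda$ and satisfies
\begin{equation}\label{eq:w}
\lambda^j|\nabla^j\phi_s|\lesssim w\quad(j\le5),\qquad\|w\|_{L^1}\lesssim1,\qquad\int|v-x|\,w\,dv\lesssim R^8\zeta^3 .
\end{equation}
Integrating by parts in time,
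\begin{equation}\label{eq:Duh}
\la h_t,\phi_t\ra=\la h_{t_0},\phi_{t_0}\ra+(\cN_t-\cN_{t_0})(\phi_t)-\int_{t_0}^t(\cN_s-\cN_{t_0})(\partial_s\phi_s)\,ds+\int_{t_0}^t\mathcal E_s\,ds,
\end{equation}
where $\mathcal E=\frac12\la\mu\otimes\mu-\bar f\otimes\bar f,\cA_>\phi_s\ra-\la h,\cK_s\phi_s\ra$.

We have $\cK_s\varphi_\lambda=\varphi_\lambda*\cK_s\tilde\varphi_\lambda$, and $\|\cK_s\tilde\varphi_\lambda\|_{L^1}\lesssim R^2\lambda^{-\nu}$ by Lemma \ref{lem:A}$(iii)$. So $\partial_s\phi_s$ is a superposition of translates of $\varphi_\lambda$ with total weight $O(R^2\lambda^{-\nu})$. The two terms of \eqref{eq:Duh} containing $\cN$ are therefore $O(R^8N^{-\e}X(\lambda))$.

\step{Step two: the initial term.} If $t_0=0$, this term is at most $X(\lambda)/4$, because $\phi_0$ is an average of translates of $\varphi_\lambda$.

Otherwise $t-t_0=t_\lambda$. Let $\xi$ lie in the support of $\hat\varphi_\lambda$. By \eqref{eq:hyp}, $\bar f_s$ gives mass at least $1/2$ to the points $v_*$ at distance at least $c$ from the line $x+\R\xi$. For these points, $z=x-v_*$ satisfies $c\le|z|\le5R$ and $|\xi\times z|\ge c|\xi|$. If $\theta\le\lambda/(5R)$, then $|\xi\cdot y|\le1$ and
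\[
\av[1-\cos(\xi\cdot y)]\gtrsim\av(\xi\cdot y)^2\ge\tfrac18\sin^2\theta\,|\xi\times z|^2\gtrsim\theta^2\lambda^{-2}.
\]
By \textbf{(H)}, the real part of the symbol of $-\cK_s$ at $\xi$ is at least $cR^{-5}\lambda^{-\nu}$. Thus $\|\phi_{t_0}\|_{L^\infty}\lesssim\lambda^{-3}e^{-cR}$, and the initial term is again at most $X(\lambda)/4$.

\step{Step three: the error term.} Write $\cA_>\phi_s=L^\sharp\phi_s(v,z)+L^\sharp\phi_s(v_*,-z)+G(v,v_*)$. Then
\[
\mathcal E=\tfrac12\la h\otimes(\mu+\bar f),G\ra+\iint L^\sharp\phi_s(v,v-v_*)\,\mu(dv)\,h(dv_*)+\la h,\psi\ra=:\mathcal E_1+\mathcal E_2+\mathcal E_3,
\]
where $\psi(v)=\int[L^\sharp\phi_s(v,v-v_*)-L^\sharp\phi_s(v,x-v_*)]\,\bar f(dv_*)$. Lemma \ref{lem:A}$(iii)$ gives, for $j\le2$ in the first line and $i+j\le3$ in the second,
\begin{align}
\lambda^j|\nabla^jG|&\lesssim\int_0^\pi\beta\,\big(\one_{|z|\le2\zeta}+\one_{\theta>\zeta^3}\big)\big(\Psi_\theta(v,z)+\Psi_\theta(v_*,-z)\big)\,d\theta,\label{eq:G}\\
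\lambda^i\zeta^j|\nabla_v^i\nabla_z^jL^\sharp\phi_s|&\lesssim\int_0^{\zeta^3}\beta\,\Psi_\theta(v,z)\,d\theta .\label{eq:Ls}
\end{align}
In the second line we used that $|z|^{-1}+\theta/\lambda\le2/\zeta$ on the support of $L^\sharp$.

By \eqref{eq:Psi}, the integral of the right side of \eqref{eq:G} over $B_{3R}\times B_{3R}$ is
\[
O\big(1+\lambda^{-\nu}\zeta^{3+\gamma+\nu}+R^3\zeta^{-3\nu}\big)=O(R^3\lambda^{-3\nu/4}).
\]
The same holds with $3\zeta$ in place of $2\zeta$, which accounts for the stars. Lemma \ref{lem:dual} at scale $\lambda$ gives $|\mathcal E_1|\lesssim R^3\lambda^{-3\nu/4}X(\lambda)$.

For $\mathcal E_2$, apply Lemma \ref{lem:dual}$(ii)$ in $v_*$ at the larger scale $\zeta$, and then Lemma \ref{lem:dual}$(i)$ in $v$. This gives $|\mathcal E_2|\lesssim R^5\lambda^{-\nu}X(\zeta)=R^5\lambda^{9/8-\nu}X(\lambda)$.

For $\mathcal E_3$, write the difference in $\psi$ as the integral of $(v-x)\cdot\nabla_zL^\sharp\phi_s$ along a segment. By \eqref{eq:Ls} and $\bar f\lesssim1$, for $j\le2$ and $v\in B_{4R}$,
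\[
\lambda^j|\nabla^j\psi(v)|\lesssim\frac{|v-x|+\lambda}\zeta\int_{|z|\le5R}\int_0^{\zeta^3}\beta\,\Psi_\theta(v,z)\,d\theta\,dz .
\]
Here $|y|\lesssim R\zeta^3$. By \eqref{eq:w}, the integral in $v$ of the right side is $O(R^{13}\zeta^2\lambda^{-\nu})$. Hence $|\mathcal E_3|\lesssim R^{13}\lambda^{1/2-\nu}X(\lambda)$.

Altogether $\int_{t_0}^t|\mathcal E_s|\,ds\lesssim R^{19}\lambda^{\nu/4}X(\lambda)\le R^{-1}X(\lambda)$, by the choice of $\lambda_0$. The lemma now follows from \eqref{eq:Duh}.
\end{proof}

\subsection{Conclusion}
If $\tau\le T$, right continuity implies that at time $\tau$ either $\max_i|V_i|>R$, or $\|\Delta_\lambda h_\tau\|_{L^\infty}\ge X(\lambda)$ for some dyadic $\lambda\in[\ell,1]$. With overwhelming probability, Lemma \ref{lem:mom}, estimate \eqref{eq:low} and Lemma \ref{lem:small} exclude both. This proves Theorem \ref{thm:tau}.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:rough}}

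\subsection{Rates of convergence}
For $(i)$, normalize $\phi$ and let $\phi_s$ be as in Lemma \ref{lem:large}. Independence and the bound $|\phi_0|\lesssim\la v\ra^2$ give $\E|\la h_0,\phi_0\ra|^2\lesssim1/N$. On $\Omega_0\cap\{\tau=\infty\}$, the lemma bounds the second moment of $\la h_t,\phi\ra-\la h_0,\phi_0\ra$ by $C/N$. The complement of this event has probability at most $1/N$, and $\phi$ is bounded. This proves $(i)$.

For $(ii)$, assume $\tau=\infty$. Since $\e$ is arbitrarily small, a loss $N^{C\e}$ is acceptable. The first bound is Lemma \ref{lem:dual}$(ii)$ when $\lambda\ge\ell$. When $N^{-1/3}\le\lambda<\ell$, its left side is $O((\ell/\lambda)^3\|\psi\|_{L^\infty})$ by regularity, which suffices.

Next let $\psi$ be $1$-Lipschitz with $\psi(0)=0$. Decompose it into $\psi*\rho_1$, the pieces $\psi*(\rho_\lambda-\rho_{2\lambda})$ for dyadic $\lambda\in[\ell,\frac12]$, and a remainder of size $O(\ell)$. Lemma \ref{lem:dual}$(ii)$ gives $|\la h_t,\psi\ra|\lesssim\ell+R^4\sum_\lambda\lambda X(\lambda)\lesssim R^4\ell$. This is the bound on $W_1$.

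For $W_2$, replace $f_t$ by the normalization of $\bar f_t$, and convolve both measures with $\rho_\ell$. This changes the distance by $O(\ell)$. By Kantorovich duality, the squared distance between the new measures is at most $\la h_t,\psi*\rho_\ell\ra+N^{-10}$, for a potential $\psi$ such that $\psi(0)=0$, $\nabla^2\psi\le2\,\mathrm{Id}$, and $|\nabla\psi|\lesssim R$ on $B_{5R}$. The last two properties show that $\nabla^2\psi$ is a measure of total variation $O(R^3)$ on $B_{4R}$. Lemma \ref{lem:dual}$(ii)$ with $\zeta=1$ then gives $W_2^2\lesssim\ell^2+R^5X(1)$. Theorem \ref{thm:main} is proved.

\subsection{Uniqueness for measure data}
From now on $\gamma+\nu>0$, so that $0<\gamma+2<2$. If $f_0$ is a Dirac mass, the conservation laws force $f_t=f_0$. Otherwise let $f$ and $\tilde f$ be two weak solutions starting from $f_0$, and put $g=\frac12(f+\tilde f)$. By Proposition \ref{prop:reg}, $J(g_s)$ is integrable in time.

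Given $\phi\in C^2_c$, let $\phi_s$ be as in Proposition \ref{prop:lin}. Its Hessian is bounded uniformly in $\ell$ and $\theta_0$. Since $\cA\phi_s$ is symmetric in $(v,v_*)$,
\[
\la f_t-\tilde f_t,\phi\ra=\int_0^t\big\la(f_s-\tilde f_s)\otimes g_s,(\cA-\tilde\cA)\phi_s\big\ra\,ds=O(\theta_0^{2-\nu}+\ell^{\gamma+2}).
\]
Letting $\ell,\theta_0\to0$ gives $f=\tilde f$.

\subsection{Tightness and conclusion}
The energy $\la\mu^N_t,|v|^2\ra$ is a nonnegative local martingale. With probability close to $1$, uniformly in $N$, it therefore stays below a large constant, and $\mu^N_t$ stays in a $W_1$-compact set. For $\phi\in C^2_c$,
\[
\la\mu^N_t,\phi\ra=\la\mu^N_0,\phi\ra+\frac12\int_0^t\la\mu^N_s\otimes\mu^N_s,\cA^N\phi\ra\,ds+M_t,
\]
where $M$ is a martingale with $\E\sup_{t\le T}M_t^2\lesssim1/N$. Both $\cA\phi$ and $\cA^N\phi$ are $O(|z|^{\gamma+2})$. By \eqref{eq:cut}, their difference is $O(N^{-4}|z|^{\gamma+2}+N^{-(\gamma+2)/3})$.

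Hence $(\mu^N)$ is tight in the Skorokhod space over $W_1$, and its limit points are continuous in time with bounded energy. The function $\cA\phi$ is continuous and subquadratic, so every limit point is almost surely a weak solution starting from $f_0$. Taking independent initial velocities proves existence. Uniqueness then gives the convergence of the whole sequence, which is uniform in time because the limit is continuous. Theorem \ref{thm:rough} is proved. The argument applies equally to any solution of the martingale problem with $\vartheta_N\equiv1$.

\appendix

\section{Properties of the collision parametrization}\label{app:A}

Let $e$ be a unit vector and $|t|\le|z|/2$. Let $S(t)$ be the product of a dilation and a rotation in the plane of $z$ and $e$, such that $S(t)z=z+te$. It maps the uniform law on the circle of jumps attached to $(z,\theta)$ to the one attached to $(z+te,\theta)$. This is Tanaka's coupling \cite{Tan}. Derivatives in $z$ can thus be computed by substituting $y(t)=S(t)y$, and
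\begin{equation}\label{eq:S}
|y^{(j)}(t)|\lesssim\theta|z|^{1-j},\qquad\av y(t)=-\sin^2(\theta/2)(z+te).
\end{equation}
Write $y_j=y^{(j)}(0)$, and let $H,H',H_*'$ be the Hessians of $\phi$ at $v,v',v'_*$. Differentiating in $v$ in the direction $e$,
\begin{align}
\partial_eA_\theta\phi&=\av\big[(\nabla\phi(v')-\nabla\phi(v))\cdot e+(\nabla\phi(v')-\nabla\phi(v'_*))\cdot y_1\big],\label{eq:D1}\\
\partial_e^2A_\theta\phi&=\av\big[e\cdot(H'-H)e+2e\cdot H'y_1+y_1\cdot(H'+H'_*)y_1+(\nabla\phi(v')-\nabla\phi(v'_*))\cdot y_2\big].\label{eq:D2}
\end{align}

\begin{lemma}\label{lem:A}
\begin{itemize}
\item[$(i)$] If $\|\nabla^2\phi\|_{L^\infty}\le1$ and $j\le2$, then $|\nabla_v^jA_\theta\phi|+|\nabla_{v_*}^jA_\theta\phi|\lesssim|z|^{2-j}$ and
\[
\big|\nabla_z^j\,\av[\phi(v+y)-\phi(v)-y\cdot\nabla\phi(v)]\big|\lesssim\theta^2|z|^{2-j}.
\]
\item[$(ii)$] If $w$ is slowly varying at scale $\lambda$, then so is $(v,z)\mapsto\av w(v+y)$, uniformly in $\theta$.
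\item[$(iii)$] Suppose in addition that $\lambda^j|\nabla^j\phi|\le w$ for $j\le5$. For $|z|\ge\lambda$ and $i+j\le3$,
\[
|\nabla_v^i\nabla_z^jL_\theta\phi|\lesssim\lambda^{-i}\Big(\frac1{|z|}+\frac\theta\lambda\Big)^j\Big(1\wedge\frac{\theta|z|}\lambda\Big)^2\big(w(v)+\av w(v+y)\big).
\]
For $|z|\le\lambda$ and $j\le2$, we have $|\nabla^jA_\theta\phi|\lesssim\theta^2\lambda^{-2}|z|^{2-j}w(v)$.
\end{itemize}
\end{lemma}

\begin{proof}
The first bound in $(i)$ follows from \eqref{eq:S}--\eqref{eq:D2} and symmetry. For the second, the first two derivatives of the bracket are $(\nabla\phi(v')-\nabla\phi(v))\cdot y_1$ and $y_1\cdot H'y_1+(\nabla\phi(v')-\nabla\phi(v))\cdot y_2$.

For $(ii)$, if $|z|\le10\lambda$, the average is comparable to $w(v)$. Otherwise use $|y(t)-y|\lesssim|t|$.

In $(iii)$, each derivative in $z$ costs $1/|z|$ or $\theta/\lambda$, by \eqref{eq:S}. If $\theta|z|\ge\lambda$, differentiate the definition of $L_\theta$. If $\theta|z|\le\lambda\le|z|$, differentiate instead
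\[
L_\theta\phi=-\sin^2(\theta/2)\,z\cdot\nabla\phi(v)+\int_0^1(1-s)\,\av[y\cdot\nabla^2\phi(v+sy)y]\,ds,
\]
and note that $\theta^2|z|/\lambda\le(\theta|z|/\lambda)^2$. If $|z|\le\lambda$, add this formula to the one for $(v_*,-z)$. The two first-order terms combine into $-\sin^2(\theta/2)\int_0^1z\cdot\nabla^2\phi(v_*+sz)z\,ds$, and each derivative costs at most $C/|z|$.
\end{proof}

\section{Regularization by grazing collisions}\label{app:B}

We prove Proposition \ref{prop:reg}. Since $A_{\pi-\theta}=A_\theta$, we may assume that $\beta$ vanishes on $(\pi/2,\pi)$. The variance of $g_t$ is conserved, so $g_t$ is never a Dirac mass. By weak continuity there is $c>0$ such that, for all $t\le T$, $g_t$ gives mass at least $c$ to the complement of every ball of radius $c$.

Let $u(t,x)=\int\chi((v-x)/\lambda)\,g_t(dv)$ and $D_\lambda(t)=\max_xu(t,x)$. A ball of radius $k\lambda$, with $k\ge1$, has mass $O(k^3D_\lambda)$. We claim that there is $C_1$ such that, for every $k\ge4$, all small enough $\lambda$ and almost every $t$,
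\begin{equation}\label{eq:claim}
D_\lambda>C_1k^{-2}D_{k\lambda}\quad\Longrightarrow\quad D_\lambda'\le-c_k\lambda^{-\nu}D_\lambda .
\end{equation}
The function $D_\lambda$ is Lipschitz. For almost every $t$, we have $D'_\lambda=\frac12\la g\otimes g,\cA\phi\ra$, where $\phi=\chi((\cdot-x)/\lambda)$ and $x$ is a maximum point of $u(t,\cdot)$. Put $\delta=(\gamma+\nu)/10$ and $\Lambda=\lambda^{1-\delta}$, and let $E$ be the ball of radius $\Lambda$ centred at $x$. On $E\times E$ we keep $\frac12\cA\phi$. Elsewhere we replace it, by symmetry, with $|z|^\gamma\int\beta\,L_\theta\phi(v,z)\,d\theta$.

\step{Partners $v_*\in E$.} If $v\in E$, the integrand is $O(\lambda^{-2}\Lambda^{\gamma+2})$. If $v\notin E$, only collisions with $|v'-x|\le2\lambda$ count. For these, $|y|\ge\Lambda/2$, and $|z|\le\sqrt2|v'-v_*|\le2\Lambda$. The integrand is then $O(\Lambda^\gamma)$, and $|v-x|\le3\Lambda$. In total we get
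\begin{equation}\label{eq:near}
O\big(\lambda^{-2}\Lambda^{\gamma+2}(\Lambda/\lambda)^3D_\lambda\big)=O(\lambda^{5\delta-\nu}D_\lambda).
\end{equation}

\step{Partners $v_*\notin E$.} Fix $v_*$, and let $z_0=x-v_*$. Only those $v$ with $|z_0|/2\le|z|\le2|z_0|$ contribute. Fix a large constant $K\ge k$, and split the angles at $K\lambda/|z_0|$.

For the large angles we discard the loss term. Let $w=\la(\cdot-x)/\lambda\ra^{-4}$. By Lemma \ref{lem:A}$(ii)$,
\[
\int\av\phi(v+y)\,g(dv)\lesssim D_\lambda\lambda^{-3}\int\av w(v+y)\,dv=D_\lambda\lambda^{-3}\cos^{-3}(\theta/2)\,\|w\|_{L^1}\lesssim D_\lambda .
\]
The equality follows from rotation invariance around $v_*$ and from $|z+y|=|z|\cos(\theta/2)$. So the large angles contribute at most $C|z_0|^{\gamma+\nu}(K\lambda)^{-\nu}D_\lambda$.

For the small angles, only $|v-x|\lesssim K\lambda$ matters. By Lemma \ref{lem:A}$(iii)$ with constant $w$, replacing $z$ by $z_0$ costs at most $C_K\lambda^\delta|z_0|^{\gamma+\nu}\lambda^{-\nu}D_\lambda$. What remains is
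\[
|z_0|^\gamma\int_0^{K\lambda/|z_0|}\beta\,\big[\av u(t,x-y)-D_\lambda\big]\,d\theta .
\]
The bracket is nonpositive, so we may keep only the angles with $k\lambda/2\le\theta|z_0|\le k\lambda$. They have $\beta$-measure comparable to $(|z_0|/k\lambda)^\nu$. Under this measure, the projection of $y$ on $z_0^\perp$ has density $O((k\lambda)^{-2}(|z_0|/k\lambda)^\nu)$. For given $v$, the jumps with $|v+y-x|\le2\lambda$ project into a disc of radius $2\lambda$, and there are none unless $|v-x|\le k\lambda$. The total contribution of $v_*$ is thus at most
\[
|z_0|^{\gamma+\nu}\lambda^{-\nu}\Big[k^{-\nu}\big(Ck^{-2}D_{k\lambda}-cD_\lambda\big)+\big(CK^{-\nu}+C_K\lambda^\delta\big)D_\lambda\Big],
\]
with $c$ and $C$ independent of $k$ and $K$. Take $C_1=2C/c$, then $K$ large, then $\lambda$ small. Since $\int_{E^c}|z_0|^{\gamma+\nu}g(dv_*)\gtrsim1$, the resulting negative term absorbs \eqref{eq:near}. This proves \eqref{eq:claim}.

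\step{Iteration.} Choose $\alpha\in(|\gamma|,\nu)$. As $\alpha<2$, we can fix $k$ with $C_1k^{-2}\le\frac12k^{-\alpha}$. For small $\lambda$ and $t\ge\lambda^\alpha$, \eqref{eq:claim} gives
\[
D_\lambda(t)\le e^{-c_k\lambda^{\alpha-\nu}}+\tfrac12k^{-\alpha}\sup_{[t-\lambda^\alpha,t]}D_{k\lambda}\le\tfrac12\lambda^\alpha+\tfrac12k^{-\alpha}\sup_{[t-\lambda^\alpha,t]}D_{k\lambda}.
\]
By induction, $D_{k^{-j}\lambda}(t)\le k^{-j\alpha}$ for all $j\ge0$ as soon as $t\ge\sum_{i\ge1}(k^{-i}\lambda)^\alpha$. Summing over $j$, we get $J(g_t)\lesssim\lambda^\gamma$ for $t\ge C\lambda^\alpha$. Hence $J(g_t)\lesssim1+t^{\gamma/\alpha}$, which is integrable. \qed

\section{Proof of Proposition \ref{prop:close}}\label{app:C}

We drop the time variable until the last step.

\step{Step one: scales.} Set
\[
p=\frac\nu4,\qquad\varrho=\ell^{1+\nu/3+\nu^2/9},\qquad r=\varrho\,\ell^{\nu^3/30},\qquad r'=\frac r{n^2},\qquad d(z)=(|z|^2+\varrho^2)^{1/2},
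\]
so that $r\ll\varrho\ll\ell$. Define $a$ by $\ell^a=\varrho^{2-p}\ell^{p-\nu}$, that is,
\[
a=2-\frac{\nu(12-5\nu+\nu^2)}{36}.
\]
This decreases from $2$ to $5/3$ as $\nu$ goes from $0$ to $2$, and $a>2-\nu$ because $\varrho\ll\ell$. We have
\begin{align}
N^{-1}|z|^\gamma&\ll d(z)^{-\nu}&&\text{for }r'\le|z|\le1,\label{eq:K1}\\
N^{-1}|z|^{\gamma+2}&\ll\varrho^{2-p}d(z)^{p-\nu}&&\text{for }r'\le|z|\le2\ell.\label{eq:K2}
\end{align}
Indeed, $|z|^{-3}d(z)^\nu$ is decreasing, and $N^{-1}r'^{-3}\varrho^\nu\prec\ell^{\nu^3/90}$ since $(3-\nu)(1+\nu/3+\nu^2/9)=3-\nu^3/9$. This gives \eqref{eq:K1}, and hence \eqref{eq:K2} for $|z|\le\varrho$. For $|z|\ge\varrho$, both sides of \eqref{eq:K2} are comparable to powers of $|z|$. It remains to check $|z|=2\ell$, where the claim is $\ell^{\gamma+5}\ll\ell^a$.

In all configurations considered below, a ball of radius $10\ell$ contains at most $n$ particles. For regular $V$, \eqref{eq:J} and \eqref{eq:K1} give
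\begin{equation}\label{eq:K3}
\frac1N\sum_{k:\,|z_{ik}|>r'}|z_{ik}|^{\gamma+\nu}\prec1 .
\end{equation}

\step{Step two: the corrected observable.} Let $m=\lambda^{-2}w$, $m_i=m(V_i)$ and $d_{ij}=d(z_{ij})$. The function $m$ is slowly varying at scale $\ell$, and $m\le\lambda^{-2}\le\ell^{-2}$. We write $m$ for its local value when no confusion can arise. Define
\[
U(v,\tilde v)=-\varrho^{2-p}\big(m(v)+m(\tilde v)\big)\,d(v-\tilde v)^p\,\chi\Big(\frac{v-\tilde v}\ell\Big),\qquad
\Psi(V)=\sum_i\phi(V_i)+\sum_{i<j}U(V_i,V_j).
\]
The pair term is a Lyapunov function that controls the time particles spend near each other. We have $|\nabla^jU|\lesssim\varrho^{2-p}m\,d^{p-j}$ for $j\le2$. Hence
\begin{equation}\label{eq:Hess}
|\nabla_i\Psi|\lesssim\lambda m_i,\qquad|\nabla_i^2\Psi|\lesssim nm_i,\qquad|\nabla_i\nabla_j\Psi|\lesssim m_i\one_{|z_{ij}|\le2\ell}\quad(i\ne j).
\end{equation}

A partition $\cP$ of $\{1,\dots,N\}$ is \emph{admissible} if each block consists of particles at mutual distances at most $10r$. Let $x_I$ be the barycentre of the block $I$. Let $Y$ be the configuration obtained by moving each particle to the barycentre of its block. Set
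\[
F_\cP(V)=\Psi(Y)+n^3\sum_{I\in\cP}m(x_I)\sum_{\substack{i,j\in I\\ i\ne j}}\big(|z_{ij}|^2-r^2\big),\qquad F=\min_{\cP\text{ admissible}}F_\cP,\qquad\Theta_\cP=F_\cP-\Psi(V).
\]
The penalty is a form of the correlation clustering cost \cite{BBC}.

Since $\Psi$ is symmetric, its gradients in the variables of a collapsed block are equal. By Taylor's formula at the collapsed configuration and \eqref{eq:Hess}, collapsing one block changes $\Psi$ by $O(n^2mr^2)$. Collapsing the blocks one after another, we can write $\Theta_\cP=\sum_I\Theta_I$. Here $|\Theta_I|\prec m(x_I)r^2$, $\Theta_I$ vanishes for singletons, and $\Theta_I$ depends only on the particles within $3\ell$ of $I$. Together with $|U|\lesssim\ell^{a+\nu}m$ and $r^2\le\ell^{a+\nu}$, this proves \eqref{eq:F}.

\step{Step three: minimizing partitions.} Let $V$ be regular and let $\cP$ be a minimizer. We claim that its blocks have diameter at most $2r$, and that two particles at distance at most $r'$ lie in the same block.

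Put $c_{ij}=|z_{ij}|^2-r^2$. When we rearrange one or two neighbouring blocks, the change in $\Psi(Y)$ and the effect of the variations of $m$ are both $O(n^2mr^2)$. Detaching $i$ from its block $I$ thus changes $F_\cP$ by $-2n^3m\sum_{j\in I\setminus i}c_{ij}+O(n^2mr^2)$. This is nonnegative, so $\sum_{j\in I}|z_{ij}|^2\le|I|r^2$. Hence $|V_i-x_I|\le r$.

Suppose now that $i\in I$, $k\in I'\ne I$ and $|z_{ik}|\le r'$. We may move $i$ into $I'$, or $k$ into $I$, and both partitions are admissible. Up to $O(n^2mr^2)$, the two changes of $F_\cP$ add up to
\[
2n^3m\Big[2c_{ik}+\sum_{j\in I'\setminus k}(c_{ij}-c_{kj})+\sum_{j\in I\setminus i}(c_{kj}-c_{ij})\Big]=2n^3m\big[-2r^2+O(nrr')\big].
\]
As $nrr'=r^2/n$, one of the two moves decreases $F_\cP$. This contradiction proves the claim.

It now suffices to prove that $\partial_sF+e^{-F}\mathcal L^Ne^F\le\cD$ at $V$. After a jump, we bound $F$ from above by using an admissible partition of our choice.

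\step{Step four: collisions with $|z_{ik}|\le r'$.} Both particles belong to one block $I$, and we keep the partition $\cP$. Let $Q=\sum_{j\in I}|V_j-x_I|^2$, so that $\sum_{j,j'\in I}|z_{jj'}|^2=2|I|Q$. In Kac's system, the collision preserves $x_I$ and $Q$, and therefore $F_\cP$.

In Nanbu's system, the jumps $V_i\mapsto V_i+y$ and $V_k\mapsto V_k-y$ have the same rate, and we treat them together. They move $x_I$ by $\pm y/|I|$. By \eqref{eq:y}, the two increments of $Q$ add up to
\[
2y\cdot z_{ik}+2(1-1/|I|)|y|^2=-2|y|^2/|I| .
\]
The first-order terms in $x_I$ cancel. By \eqref{eq:Hess}, the two increments of $F_\cP$ therefore add up to $-4n^3m|y|^2+O(nm|y|^2)$. Each increment is $O(\lambda m|y|)$, so its square is $O(m|y|^2)$. For both systems, these collisions thus make a nonpositive contribution to $\mathcal L^Ne^F$.

\step{Step five: the other collisions.} Let $|z_{ik}|>r'$. We keep $\cP$ if $|y|\le r$. Otherwise we turn the moving particles into singletons. The increment of $F$ is at most $\delta_\phi+\delta_\Theta+\delta_U$, where these are the increments of $\sum_i\phi(V_i)$, of $\Theta$, and of $\sum_{i<j}U$. All three are bounded. We can therefore use $e^x-1\le x+Cx^2$ and estimate $\delta+C\delta^2$ separately for each. Put
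\[
\cG=\varrho^{2-p}\sum_{i\ne j,\ |z_{ij}|\le3\ell}m_i\,d_{ij}^{p-\nu},
\]
and call a term \emph{negligible} if it is $\ll\cG$ or $\prec\ell^a\lambda^{-2}\cW$. We shall find one term below $-cR^{-3}\cG$, which absorbs all terms of the first kind.

\smallskip\noindent\emph{The term $\delta_\phi$.} It contributes at most $\frac N2\la\mu\otimes\mu,\cA^N_>\phi\ra+C\Gamma$, plus $O(N^{-1}m_i|z_{ik}|^{\gamma+2})$ for each pair with $r'<|z_{ik}|\le2\ell$. These last terms are negligible by \eqref{eq:K2}.

\smallskip\noindent\emph{Jumps with $|y|>\ell$.} Here $|\delta_\Theta|+|\delta_U|\prec\ell^{a+\nu}\big(m_i+m_k+m(V_i+y)+m(V_k-y)\big)$. The contribution is negligible, by \eqref{eq:J} and the definition of $\cW$. From now on $|y|\le\ell$.

\smallskip\noindent\emph{The term $\delta_\Theta$.} Let $m'_i=m_i$ if a block with at least two elements lies within $5\ell$ of $V_i$, and $m_i'=0$ otherwise. Such a block contains a pair with $d\le2\varrho$, so
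\begin{equation}\label{eq:mp}
\sum_im_i'\prec\varrho^{\nu-2}\cG .
\end{equation}
If $|y|>r$, Step two gives $|\delta_\Theta|\prec r^2(m_i'+m_k')$. If $|y|\le r$, we use Taylor's formula. The second derivatives of $\Theta_\cP$ in $V_i$ and $V_k$ are $\prec m_i'+m_k'$. Also $|\nabla_i\Theta_\cP|\prec rm_i'$, because the derivative of $\Psi(Y)$ with respect to $V_i$ equals $(\nabla_i\Psi)(Y)$. Since $|\av y|=|y|^2/|z_{ik}|\le n^2|y|^2/r$, in both cases
\[
\big|\av[\delta_\Theta+C\delta_\Theta^2]\big|\prec(|y|\wedge r)^2(m_i'+m_k').
\]
By \eqref{eq:y}, \eqref{eq:K3} and \eqref{eq:mp}, the total is $\prec(r/\varrho)^{2-\nu}\cG$, which is negligible.

\smallskip\noindent\emph{The term $\delta_U$.} It is a sum of at most $2n+1$ increments, so its square is $\prec$ the sum of their squares.

Consider first the increment of $U(V_i,V_k)$, which vanishes unless $|z_{ik}|\le3\ell$. Its average over $\omega$, and its square, are $O(\theta^2\varrho^{2-p}m_id_{ik}^p)$. For $\theta\le1/4$ this follows from Taylor's formula and \eqref{eq:y}. For larger $\theta$ it holds because $|z_{ik}|$ does not increase. This term is negligible by \eqref{eq:K1}.

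The other increments have the form $u(V_i+y)-u(V_i)$, where $u=U(\cdot,V_j)$, $j\ne i,k$ and $|z_{ij}|\le3\ell$. In both systems they occur at rate $N^{-1}\kappa^N_{z_{ik}}(dy)$. Write $d=d_{ij}$, $z=z_{ik}$ and $\mathfrak m=\varrho^{2-p}m_i$. For every vector $y$ with $|y|\le\ell$,
\begin{equation}\label{eq:Hol}
|u(V_i+y)-u(V_i)|\lesssim\mathfrak m\min(|y|d^{p-1},|y|^p).
\end{equation}
As $2p<\nu$, the square of this bound has $\kappa_z$-integral $O(\mathfrak m^2|z|^{\gamma+\nu}d^{2p-\nu})$. Since $\mathfrak md^p\ll1$, the squares are negligible by \eqref{eq:K3}.

Let $\bar y=\av y$ be the centre of the circle of jumps, so that $|\bar y|\le\theta^2|z|$. Using \eqref{eq:Hol} and $2p<\nu$ again,
\[
\frac1N\int_{|y|\le\ell}|u(V_i+\bar y)-u(V_i)|\,d\kappa_z\lesssim\frac{\mathfrak m}N|z|^\gamma d^p\min\Big(\frac{|z|}d,\Big(\frac{|z|}d\Big)^{\nu/2}\Big).
\]
The sum over those $k$ with $|z|\ge\ell$ is $\prec\mathfrak md^{p-\nu/2}\ll\mathfrak md^{p-\nu}$. For each of the at most $n$ other indices $k$, \eqref{eq:K1} shows that the right side is $\ll\mathfrak md^{p-\nu}$ if $|z|\ge d$, and $\ll\mathfrak md_{ik}^{p-\nu}$ if $|z|\le d$. These terms are negligible.

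It remains to compare the average of $u$ over the circle with its value at the centre. For any plane $\Pi$, let $\Delta_\Pi$ be the Laplacian along $\Pi$ and $x_\Pi$ the projection of $x$ on $\Pi$. Then
\[
\Delta_\Pi\,d(x)^p=p\,d(x)^{p-2}\Big(2-(2-p)\frac{|x_\Pi|^2}{d(x)^2}\Big)\ge p^2d(x)^{p-2}.
\]
The terms of $\Delta_\Pi u$ in which $m$ or $\chi$ is differentiated are $O(\mathfrak m\,d(\cdot-V_j)^{p-1}/\ell)$. Hence
\[
\Delta_\Pi u\le\mathfrak m\big(C\ell^{p-2}-c\,d(\cdot-V_j)^{p-2}\big)\qquad\text{within distance }4\ell\text{ of }V_j .
\]
The disc bounded by the circle has radius $|y|\cos(\theta/2)$ and lies within distance $|y|$ of $V_i$. Green's formula on this disc gives
\[
\av u(V_i+y)-u(V_i+\bar y)\le C\mathfrak m\ell^{p-2}|y|^2-c\,\mathfrak md^{p-2}|y|^2\one_{|y|\le d,\ \theta\le\pi/2}.
\]
By \eqref{eq:y} and \eqref{eq:K3}, the first term contributes $\prec\mathfrak m\ell^{p-\nu}=\ell^am_i$ for each pair $(i,j)$. This is negligible. For the second term, regularity provides $N/2$ indices $k$ with $c\le|z|\le2R$. For them we keep the angles $\theta\le d/(4R)$, which satisfy $|y|\le d/4\le\ell$. By \textbf{(H)} and \eqref{eq:cut}, the integral of $|y|^2$ against $\kappa^N_z$ over these angles is at least $cR^{-3}d^{2-\nu}$. Summing over $i$ and $j$ gives the announced term $-cR^{-3}\cG$.

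\step{Final step: the time derivative.} For almost every $s$, $\partial_sF=\sum_i\partial_s\phi_s(Y_i)$. Use \eqref{eq:dt}, and expand $\psi_2$ at the barycentre of each block. This gives
\[
|\partial_sF-N\la\mu,\partial_s\phi_s\ra|\prec r^{2-\nu}\sum_im_i',
\]
which is negligible by \eqref{eq:mp}. We have proved that $\partial_sF+e^{-F}\mathcal L^Ne^F\le\cD$ at every regular configuration. The jump rates are bounded and $V(s)$ is regular for $s<\tau$, so the supermartingale property follows. \qed

\section{Proof of Proposition \ref{prop:lin}}\label{app:D}

Let $\alpha(z)=(1-\chi(z/\ell))|z|^\gamma$ and $\tilde\beta=\beta\wedge\theta_0^{-1-\nu}$, which are both bounded. Since $\sqrt{1-\chi}$ is smooth,
\[
|z||\nabla\alpha|\lesssim\sqrt{\alpha|z|^\gamma},\qquad|z|^2|\nabla^2\alpha|\lesssim|z|^\gamma .
\]
By Lemma \ref{lem:A}$(i)$, the map $\phi\mapsto\int\tilde\cA\phi\,dg_s$ is bounded for the norm $|\phi(0)|+|\nabla\phi(0)|+\|\nabla^2\phi\|_{L^\infty}$. Picard iteration therefore gives the solution.

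Fix $v,v_*$ and a unit vector $e$. Let $M=\|\nabla^2\phi\|_{L^\infty}$ and, with the notation of Appendix \ref{app:A}, set
\[
\mathfrak d(\theta)=M-\av[e\cdot H'e]\in[0,2M],\qquad\text{so that}\qquad\mathfrak d(0)=M-\partial_e^2\phi(v).
\]
The matrix $M\,\mathrm{Id}-H'$ is nonnegative, with norm at most $2M$. Hence
\begin{equation}\label{eq:eig}
\av|H'e-Me|\le\sqrt{2M\mathfrak d(\theta)} .
\end{equation}
By \eqref{eq:S}, $|\av y_1|\le\theta^2$ and $\av y_2=0$. Also $\nabla\phi(v')-\nabla\phi(v'_*)=\nabla\phi(v)-\nabla\phi(v_*)+O(M\theta|z|)$. Inserting these facts and \eqref{eq:eig} in \eqref{eq:D2},
\[
\partial_e^2A_\theta\phi\le\mathfrak d(0)-\mathfrak d(\theta)+C\theta\sqrt{M\mathfrak d(\theta)}+CM\theta^2 .
\]
In \eqref{eq:D1}, write $(\nabla\phi(v')-\nabla\phi(v))\cdot e$ as the integral of $H'e\cdot\partial_\theta y$ over the angles between $0$ and $\theta$, at fixed $\omega$. As $|\partial_\theta y|=|z|/2$, \eqref{eq:eig} gives
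\[
|\partial_eA_\theta\phi|\lesssim|z|\Big(M\theta^2+\int_0^\theta\sqrt{M\mathfrak d(\theta')}\,d\theta'\Big).
\]
Finally, $|A_\theta\phi|\lesssim M\theta^2|z|^2$. Both $\theta\tilde\beta(\theta)$ and $\int_\theta^\pi\tilde\beta$ are $O((\theta+\theta_0)^{-\nu})$. With $\Lambda=\|\alpha\|_{L^\infty}\|\tilde\beta\|_{L^1}$, Leibniz's rule and Fubini's theorem give
\[
\partial_e^2\tilde\cA\phi\le\Lambda\mathfrak d(0)-\alpha\int_0^\pi\tilde\beta\,\mathfrak d\,d\theta+CM|z|^\gamma+C\sqrt{M\alpha|z|^\gamma}\int_0^\pi(\theta+\theta_0)^{-\nu}\sqrt{\mathfrak d}\,d\theta .
\]

For $\theta\ge1/K_0$ we use $\mathfrak d\le2M$ in the last integral. For $\theta<1/K_0$ we have $\tilde\beta\gtrsim(\theta+\theta_0)^{-1-\nu}$. By Young's inequality, that part of the last term is at most
\[
\alpha\int_0^\pi\tilde\beta\,\mathfrak d\,d\theta+CM|z|^\gamma\int_0^\pi(\theta+\theta_0)^{1-\nu}\,d\theta,
\]
and the final integral is bounded because $\nu<2$. Therefore
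\[
\partial_e^2\tilde\cA\phi(v,v_*)\le\Lambda\big(M-\partial_e^2\phi(v)\big)+CM|z|^\gamma .
\]

Integrate this against $g_s(dv_*)$, and apply it to $\pm\phi_s$. Multiply by $e^{\Lambda(t-s)}$, integrate in time, and take the supremum over $v$, $e$ and the sign. The function $\bar M(s)=e^{\Lambda(t-s)}\|\nabla^2\phi_s\|_{L^\infty}$ then satisfies
\[
\bar M(s)\le\bar M(t)+\int_s^t\big(\Lambda+CJ(g_u)\big)\bar M(u)\,du .
\]
After applying Gronwall's lemma, the factors involving $\Lambda$ cancel, and the proposition follows. \qed

\end{document}
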